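# Which analytic activations make deep networks identifiable?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the real-analytic activations for which a generic deep network is determined by the function it computes. Suppose that $\sigma$ is not of the form $\alpha e^{\kappa t}+p(t)$ with $p$ a polynomial. Then almost every fully connected $\sigma$-network, of any depth and with input and hidden widths at least two, is determined up to neuron permutations and affine symmetries of $\sigma$. Its architecture is also determined, among all such architectures with at most as many parameters. For the excluded activations, generic fibres of wide shallow networks contain curves. In particular, generic GELU, SiLU, softplus and Mish networks are identifiable up to permutations alone.

## 1. The problem and the result

Let $\sigma:\mathbb R\to\mathbb R$ be real analytic. An *architecture* is a tuple $\mathbf n=(n_0,\dots,n_{L+1})$ with $L\ge0$, $n_0,\dots,n_L\ge2$ and $n_{L+1}\ge1$. Put $d=n_0$ and $P=P(\mathbf n)=\sum_\ell n_\ell(n_{\ell-1}+1)$. A parameter $\theta=(W^\ell,b^\ell)_{\ell=1}^{L+1}\in\mathbb R^P$ defines
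$$h^0=x,\qquad q^\ell=W^\ell h^{\ell-1}+b^\ell,\qquad h^\ell=\sigma(q^\ell),\qquad f_\theta=q^{L+1}.$$

A *symmetry* of $\sigma$ is an identity $\sigma(\lambda t+\mu)=\alpha\sigma(t)+\gamma$ with $\lambda\alpha\ne0$. It lets us replace a hidden preactivation $q$ by $\lambda q+\mu$ and compensate in the next layer. These operations and the permutations within hidden layers generate a group $\Gamma$ of affine maps of $\mathbb R^P$ preserving $f_\theta$. The identifiability problem asks whether $f_\theta$ determines $\mathbf n$ and the orbit $\Gamma\theta$.

### Previous results

Fefferman [1] solved this problem for generic deep $\tanh$ networks. Vlačić and Bölcskei [2] posed it for arbitrary nonlinearities. They solved it, without genericity assumptions, for a class of "$\tanh$-type" functions [2] and for specially constructed sigmoids [3]. They explicitly leave aside identities with an affine right-hand side, such as $\sigma(t)-\sigma(-t)=t$, which GELU, SiLU and softplus satisfy. Grohs and Trödler [4] recently determined where the $\tanh$ parametrization has full rank.

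For ReLU, Grillo and Montúfar [5] obtain an open set of identifiable parameters when input and hidden widths are at least two. For generic polynomial activations of large degree, in networks without biases, see [6, 7]. Zhang [8] characterizes linear independence of deep neurons for generic analytic activations. Attention architectures are treated in [9, 10].

To my knowledge, no previous result covers an arbitrary prescribed analytic activation. For fully connected networks of arbitrary depth, the problem was open already for GELU, SiLU and sine.

### The new result

Call $\sigma$ *exceptional* if $\sigma(t)=\alpha e^{\kappa t}+p(t)$ with $\alpha,\kappa\in\mathbb R$ and $p\in\mathbb R[t]$. This includes all polynomials.

**Theorem.** *Let $\sigma:\mathbb R\to\mathbb R$ be real analytic.*

**(A)** *If $\sigma$ is not exceptional, then $\Gamma$ is countable, and the following hold for every architecture $\mathbf n$ and almost every $\theta\in\mathbb R^P$.*

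1. *The $P$ functions $\partial f_\theta/\partial\theta_i$ are linearly independent.*
2. *Let $\tilde\theta$ be any parameter of any architecture $\tilde{\mathbf n}$ with $P(\tilde{\mathbf n})\le P(\mathbf n)$. If the two networks agree on a nonempty open subset of $\mathbb R^d$, then $\tilde{\mathbf n}=\mathbf n$ and $\tilde\theta\in\Gamma\theta$.*

**(B)** *If $\sigma$ is exceptional and $m$ is large, then almost every parameter of the architecture $(2,m,1)$ lies on a nonconstant curve along which $f_\theta$ is constant.*

Part (A) covers GELU, SiLU, softplus, Mish, sine, the Gaussian, erf, arctan, and every non-polynomial rational function without real poles.

The first four satisfy $\sigma(t)\to0$ at $-\infty$ and $\sigma(t)-t\to0$ at $+\infty$. Any symmetry therefore reads $\sigma(\lambda t)=\lambda\sigma(t)$ with $\lambda>0$, and Taylor expansion gives $\lambda=1$. So for these activations $\Gamma$ consists of permutations only.

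Some bound on the size of $\tilde{\mathbf n}$ is necessary, since one can add idle neurons. The null set in (A) is not explicit, so for $\tanh$ itself [2, 4] remain sharper. One-dimensional inputs and hidden layers of width one are not treated.

### Method

The starting point is the idea of [4]: give one neuron a *private pole*, at which its competitors are holomorphic, and peel it off any linear relation. A general activation has no poles. We instead give a neuron a *private scale*, at which all its competitors look like polynomials (Lemma 2). Actual private poles return when $\sigma'$ is rational.

Peeling alone gives only infinitesimal information. To obtain global uniqueness, we study straight lines in the set of realized functions. This step is inspired by the theory of secant varieties [11], and our use of derivations by Ax [12].

**In Sections 2–6, $\sigma$ is not exceptional.**

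## 2. Preliminaries

The words *rational*, *algebraic* and *transcendental*, applied to functions of $t$, refer to the field $\mathbb R(t)$. *Irrational* means not rational.

**Lemma 1.**

(a) *The functions $\sigma,\sigma',t\sigma'$ are linearly independent modulo $\mathbb R[t]$.*

(b) *If $\lambda\neq0$, then $(\lambda t+\mu)^2\sigma''\notin\operatorname{span}(\sigma,\sigma',t\sigma')+\mathbb R[t]$.*

*Proof.* (a) Suppose a nontrivial combination $\alpha\sigma+(\lambda t+\mu)\sigma'$ is a polynomial. If $\lambda=0$, solving this equation shows that $\sigma$ is exceptional. Otherwise the Taylor coefficients $c_k$ of $\sigma$ at $-\mu/\lambda$ satisfy $(\alpha+\lambda k)c_k=0$ for large $k$, so $\sigma$ is a polynomial.

(b) Such a relation gives, for some constants $\alpha,\beta,\gamma$ and all large $k$,
$$(k(k-1)+\alpha k+\gamma)c_k+\beta(k+1)c_{k+1}=0 .$$
Either $c_k$ is eventually zero, or $|c_{k+1}/c_k|\to\infty$. The first makes $\sigma$ a polynomial, and the second contradicts analyticity. ∎

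The symmetries of $\sigma$ form a closed subgroup of $\mathrm{Aff}(\mathbb R)^2$. An element of its Lie algebra gives an identity $(\lambda t+\mu)\sigma'=\alpha\sigma+\gamma$, so it is zero by Lemma 1(a). The subgroup is therefore discrete, and **$\Gamma$ is countable**.

**Genericity.** A property is *generic* if it holds outside a countable union of zero sets of nonzero analytic functions on $\mathbb R^P$. If a point avoids such a union, then so do all but countably many points of any analytic curve through it. So does almost every point of any affine subspace through it.

If finitely many functions $e_a(\theta,x)$ are analytic, then $\dim\operatorname{span}\{e_a(\theta,\cdot)\}$ is maximal off the zero set of one nonzero analytic function, namely a minor of an evaluation matrix. We call this the *rank principle*.

For a neuron $v$, write $w_v,b_v,q_v,h_v$ for its incoming weights, bias, preactivation and output. Write $f_1$ for the first component of $f_\theta$. Generically:

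- all weights are nonzero;
- $dq_u\wedge dq_v\not\equiv0$ for distinct neurons $u,v$ of one hidden layer;
- $\partial f_1/\partial b_v\not\equiv0$ for every hidden neuron $v$.

To see this, choose $t_0$ with $\sigma'(t_0)\ne0$, and choose biases making every hidden preactivation equal to $t_0$ at $x=0$. The relevant derivatives at $0$ are then nonzero multiples of products of weight matrices. Since widths are at least two, each condition holds for some weights.

A dot denotes the derivative along a tangent vector $\dot\theta\in\mathbb R^P$.

## 3. Private scales

Let $\mathcal A=\mathbb R[t,\sigma,\sigma',\sigma'',\dots]$, and let $K$ be its fraction field. Write $K(q)=\{g(q):g\in K\}$.

For fixed generic $\theta$, let $F_\ell$ be the field of functions generated by $\mathbb R(x)$ and the $K(q_u)$ with $u$ in layers $\le\ell$. For $v$ in hidden layer $\ell$, let $\mathcal E_v$ be the $\mathbb R$-algebra generated by $x$ and the functions $\sigma^{(k)}(q_u)$, where $k\ge0$ and $u\ne v$ lies in a layer $\le\ell$. Let $E_v$ be its fraction field. Then $q_v,\dot q_v\in F_{\ell-1}\subset E_v$.

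**Lemma 2.** *For generic $\theta$ and every hidden neuron $v$:*

(a) *If $g_1,\dots,g_r\in K$ are linearly independent over $\mathbb R(t)$, then the $g_i(q_v)$ are linearly independent over $E_v$. That is, $K(q_v)$ and $E_v$ are linearly disjoint over $\mathbb R(q_v)$.*

(b) *If $g\in\mathcal A$ and $g(q_v)\in\mathcal E_v$, then $g$ is a polynomial.*

*Proof.* Choose countable sets $\mathcal B,\mathcal B'\subset\mathcal A$, where $\mathcal B$ is a basis of the $\mathbb R(t)$-span of $\mathcal A$, and $\mathcal B'$ gives a real basis of $\mathcal A/\mathbb R[t]$. Take finitely many monomials $e_a$ in the generators of $\mathcal E_v$, and let $N$ be the maximal dimension of their span. We claim that, generically,
$$\dim\operatorname{span}\{e_a\,g_i(q_v)\}=Nr\quad\text{for distinct }g_1,\dots,g_r\in\mathcal B,$$
$$\dim\operatorname{span}\{e_a,\ g_i(q_v)\}=N+r\quad\text{for distinct }g_1,\dots,g_r\in\mathcal B'.$$
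These countably many statements imply (a), after clearing denominators, and (b). By the rank principle, it suffices to verify each at one parameter.

The $e_a$ do not depend on $(w_v,b_v)$. Fix the other parameters so that the $e_a$ span a space of dimension $N$ and some coordinate $y$ of $h^{\ell-1}$ is nonconstant. Choose $x_0$ with $\Lambda:=dy(x_0)\ne0$.

Take a basis $e_1^*,\dots,e_N^*$ of this space adapted to the filtration by order of vanishing at $x_0$. Its lowest homogeneous Taylor terms $\pi_a$, of degrees $k_a$, are linearly independent. Choose $(w_v,b_v)$ so that $q_v=(y-y(x_0))/\varepsilon$, and put $x=x_0+\varepsilon\xi$. As $\varepsilon\to0$,
$$\varepsilon^{-k_a}e_a^*\to\pi_a(\xi),\qquad g_i(q_v)\to g_i(\Lambda\xi),$$
locally uniformly in $\xi$.

For $g_i\in\mathcal B$, a relation $\sum_i Q_i(\xi)g_i(\Lambda\xi)=0$ with polynomial coefficients forces each $Q_i$ to vanish on every line on which $\Lambda$ is nonconstant. So $Q_i=0$, and the products $\pi_a\,g_i(\Lambda\xi)$ are independent. For $g_i\in\mathcal B'$, the $g_i(\Lambda\xi)$ are independent modulo polynomials. Linear independence is an open condition, so both claims hold for small $\varepsilon$. ∎

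## 4. Peeling

For $v$ in a layer $\ell\ge2$, with weights $w_k$ and bias $b$, we have
$$\dot q_v=\dot b+\sum_k\big(\dot w_k\,\sigma(q_k)+w_k\,\sigma'(q_k)\,\dot q_k\big),\tag{1}$$
where $k$ runs over layer $\ell-1$. The $k$-th summand lies in the compositum $F_{\ell-2}K(q_k)$. The next three lemmas use the absence of mixed terms in (1).

**Lemma 3.** *Let $\sigma$ be transcendental, $\theta$ generic and $v$ hidden. If $\dot q_v$ is algebraic over $\mathbb R(q_v)$, then $\dot q_v\in\operatorname{span}(1,q_v)$.*

*Proof.* Write $q=q_v$. In layer 1, $q$ and $\dot q$ are algebraically dependent affine functions of $x$, and the claim follows.

Let $\ell\ge2$. Choose an $\mathbb R(t)$-linear derivation $\partial$ of $K$ with $\partial\sigma=1$. By Lemma 2(a), each neuron $k$ of layer $\ell-1$ gives a derivation $D_k$ of $F_{\ell-1}$ that kills $E_k$ and sends $g(q_k)$ to $(\partial g)(q_k)$. Then $D_kq=w_k$, and $D_1D_2\dot q=0$ by (1).

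The derivation $d/dq$ extends uniquely to the algebraic extension $\mathbb R(q,\dot q)$, and on that field $D_k=w_k\,d/dq$. Hence $w_1w_2\,d^2\dot q/dq^2=0$. The constants of $d/dq$ are algebraic over $\mathbb R$ and real valued, so they are real numbers. Thus $\dot q$ is affine in $q$. ∎

**Lemma 4.** *Let $\sigma$ be algebraic and irrational. Fix $R\in\mathbb R(t)$ with $R''\ne0$. For generic $\theta$ and hidden $v$, no tangent vector satisfies $\dot q_v=R(q_v)$.*

*Proof.* This is clear in layer 1. Let $\ell\ge2$, write $q=q_v$, and fix generic parameters in the layers below $\ell$. Here $K=\mathbb R(t,\sigma)$. By Lemma 2(a), $F_{\ell-1}$ is the tensor product over $F=F_{\ell-2}$ of the fields $F(h_k)$, with $k$ in layer $\ell-1$.

Choose conjugates $h_1^*\ne h_1$ and $h_2^*\ne h_2$ in an algebraic closure $\bar F$. There are four $F$-embeddings of $F_{\ell-1}$ that replace neither, one, or both of $h_1,h_2$ by these conjugates and fix the other $h_k$. By (1), their alternating sum kills $\dot q$. So $\dot q=R(q)$ implies
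$$R(q+\delta_1+\delta_2)-R(q+\delta_1)-R(q+\delta_2)+R(q)=0,\qquad \delta_k=w_k(h_k^*-h_k).$$

The substitution $(w_1,w_2,b)\mapsto(\delta_1,\delta_2,q)$ is affine and invertible over $\bar F$. Since $R''\neq0$, the left side is a nonzero rational function of $(w,b)$ over $\bar F$. It is therefore nonzero for real $(w,b)$ outside a proper algebraic set.

Thus the conclusion holds for a dense set of $\theta$. Writing $R=R_1/R_2$ with polynomials $R_1,R_2$, the conclusion says that adjoining $R_1(q)$ increases the rank of the family $\{R_2(q)\,\partial q/\partial\theta_i\}$. By the rank principle, it is generic. ∎

For rational $\sigma$, let $O_\ell\subset\mathbb C^d$ be the set of inputs at which no preactivation in layers $\le\ell$ is a pole of $\sigma$. It is nonempty and Zariski open. All parameter derivatives of $q^{\ell+1}$ are holomorphic on it.

**Lemma 5.** *Let $\sigma$ be rational and $\theta$ generic. Suppose that*
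$$\sum_{k=1}^{n_L}\sum_{r=0}^N e_{kr}\,\sigma^{(r)}(q_k)$$
*is constant, where $k$ runs over layer $L$, $N\ge1$, and the $e_{kr}$ are holomorphic on $O_{L-1}$. If $e_{jN}=c\,\dot q_j^{\,N}$ for a constant $c\ne0$, then $\dot q_j=0$.*

*Proof.* Fix a pole $\rho$ of $\sigma$. It is not real. Write $q_j=A/B$, where $A,B$ are forms of equal degree on $\mathbb P^d$, with coefficients in $\mathbb R[\theta]$, coprime over $\mathbb R(\theta)$. They remain coprime at generic $\theta$. We first show that two further conditions are generic.

(i) The form $A-\rho B$ is squarefree. Each component of its zero set contains a point of $O_{L-1}$ at which no $q_k$ with $k\ne j$ is a pole of $\sigma$.

(ii) If $L\ge2$, then at some point of $O_{L-2}$ two neurons $u,v$ of layer $L-1$ satisfy $q_u=q_v=\rho$ and $dq_u\wedge dq_v\ne0$, while no other preactivation of that layer is a pole of $\sigma$.

Changing $b_j$ moves $A-\rho B$ in a pencil whose members are pairwise coprime and, with finitely many exceptions, squarefree. So (i) holds for all but finitely many $b_j$.

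For (ii), the map $(q_u,q_v)$ is dominant. The image of its submersive locus in $O_{L-2}$ therefore contains a nonempty Zariski open subset of $\mathbb C^2$. An arbitrarily small real change of $(b_u,b_v)$ puts $(\rho,\rho)$ in this image. Then perturb the other biases of that layer.

Both conditions thus hold on dense sets. These sets are semialgebraic by Tarski–Seidenberg, so their complements lie in hypersurfaces.

By (i), a general point of each component of $\{A=\rho B\}$ is a private pole of neuron $j$: all terms with $k\neq j$ are holomorphic there. Also, $\sigma^{(N)}(q_j)$ has a pole of strictly higher order than the lower derivatives. Hence $e_{jN}$, and so $\dot q_j$, vanishes there.

It follows that $A-\rho B$ divides the real form $\dot AB-A\dot B$. So does the coprime form $A-\bar\rho B$. Comparing degrees gives
$$\dot q_j=c'(q_j-\rho)(q_j-\bar\rho)$$
for a constant $c'$.

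If $L=1$, then $\dot q_j$ is affine in $x$, so $c'=0$. Otherwise use local coordinates $z_1=q_u-\rho$, $z_2=q_v-\rho,\dots$ at the point in (ii). The Laurent series of $q_j$ and $\dot q_j$ contain no monomial with negative exponents in both $z_1$ and $z_2$. That of $q_j^2$ does, through the product $\sigma(q_u)\sigma(q_v)$. Again $c'=0$. ∎

Define
$$\mathcal S=\begin{cases}\operatorname{span}(\sigma,\sigma')&\text{if }\sigma''\in\operatorname{span}(\sigma,\sigma')+\mathbb R[t],\\ \mathbb R\sigma&\text{otherwise.}\end{cases}$$
In the first case, which includes sine, $\sigma$ is entire. By Lemma 1(a), every nonzero $g\in\mathcal S$ is then a transcendental entire function.

**Proposition 6 (peeling).** *Let $\theta$ be generic and $g_j,\hat g_j\in\mathcal S$. Suppose that*
$$\sum_{j=1}^{n_L}\big(\hat g_j(q_j)+g_j'(q_j)\,\dot q_j\big)$$
*is constant, the sum being over layer $L$. Then $\dot q_j\in\operatorname{span}(1,q_j)$ whenever $g_j\ne0$.*

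*Proof.* Fix $j$ with $g_j\ne0$.

*Case 1: $\sigma'$ is irrational.* Then so is $g_j'$. We have $\hat g_j(q_j)+g_j'(q_j)\dot q_j\in E_j$. By Lemma 2(a), the functions $1,g_j',\hat g_j$ are dependent over $\mathbb R(t)$. So $\hat g_j+Rg_j'\in\mathbb R(t)$ for a unique $R\in\mathbb R(t)$. Subtracting, and using $g_j'(q_j)\notin E_j$, gives $\dot q_j=R(q_j)$.

If $\sigma$ is transcendental, apply Lemma 3. If $\sigma$ is algebraic, then $\mathcal S=\mathbb R\sigma$. So $R$ is either zero or a multiple of the unique $R_0\in\mathbb R(t)$ with $\sigma+R_0\sigma'\in\mathbb R(t)$. Since $R_0$ depends only on $\sigma$, Lemma 4 shows that $R$ is affine.

*Case 2: $\sigma'$ is rational and $\sigma$ is not.* Then $\sigma$ has a logarithmic term, so it is transcendental. Also $K=\mathbb R(t,\sigma)$ and $\mathcal S=\mathbb R\sigma$. For each $k$, all terms other than $\hat g_k(q_k)$ lie in $E_k$. Hence $\hat g_k=0$.

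By Lemma 2(a), the coordinates of $y=h^{L-1}$ are algebraically independent over $F_{L-2}$, where $F_{-1}=\mathbb R$. So the remaining relation is an identity of rational functions in $y$. The $q_k$ and $\dot q_k$ are polynomials of degree at most one in $y$, and the linear parts of the $q_k$ are pairwise nonproportional.

Let $\rho$ be a pole of $\sigma'$. It is not real. Only the $j$-th term can have a pole along $q_j=\rho$ or $q_j=\bar\rho$. Thus $(q_j-\rho)(q_j-\bar\rho)$ divides $\dot q_j$, which forces $\dot q_j=0$.

*Case 3: $\sigma$ is rational.* Apply Lemma 5 with $N=1$. ∎

## 5. Straight lines and full rank

Let $T_\theta$ be the span of all components of all the functions $\partial f_\theta/\partial\theta_i$. A vector field $X$ on parameter space acts on functions of $(\theta,x)$ by differentiation in $\theta$.

**Proposition 7.** *Let $L\ge1$, and let $X$ be an analytic vector field on an open set $U\subset\mathbb R^P$ with $X^2f=0$. Suppose that, along each integral curve $\theta(s)$, the spaces $T_{\theta(s)}$ together span a finite-dimensional space $V$. Then $1,q_j,Xq_j$ are linearly dependent for every $\theta\in U$ and every $j$ in layer $L$.*

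*Proof.* The conclusion is a closed condition, so it suffices to prove it on a dense set.

If $v$ is hidden and $k$ is the first neuron of the next layer, then $\partial f_1/\partial W_{kv}=h_v\,\partial f_1/\partial b_k$. Hence, at generic points of an integral curve,
$$\text{every }h_v\text{ is a quotient of two elements of }V.\tag{2}$$

*Case 1: $\sigma$ is rational.* Let $a_j$ be the output weights of $f_1$. The identity $X^2f_1=0$ has the form in Lemma 5, with $N=2$ and $e_{j2}=a_j(Xq_j)^2$. So $Xq_j=0$.

*Case 2: $\sigma$ is transcendental.* Take an integral curve through a generic point. By (2), the linear maps $(e,e')\mapsto e-h_v(s)e'$ on $V\times V$ have nonzero kernels for all but countably many $s$. The times at which $\theta(s)$ is generic and all these maps have maximal rank are dense. Fix such a time and call it $0$. Near it, the maps have nonzero kernel vectors depending analytically on $s$.

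Let $\Omega$ be an algebraic closure of the fraction field of the real-analytic functions on $\mathbb R^d$. Taylor expansion in $s$ places our functions in the Laurent series field $\Omega((s))$. The kernel vectors show that each $h_v(s)$ lies in the subfield generated by $\Omega$ and $\mathbb R((s))$. Therefore so do $q(s):=q_j(s)$ and $\sigma(q(s))$.

Write $q=q(0)$ and $\dot q=Xq_j|_{s=0}$. By Lemma 3, it suffices to show that $\dot q$ is algebraic over $\mathbb R(q)$. Suppose it is not. By Lemma 2(a), it is then transcendental over $K(q)$. Extending $\dot q$ to a transcendence basis gives a field $k$, with $K(q)\subset k\subset\Omega$, such that $\{\dot q\}$ is a transcendence basis of $\Omega/k$.

Let $D$ be the $k$-derivation of $\Omega$ with $D\dot q=1$, acting coefficientwise on $\Omega((s))$. It kills $k((s))$. The field generated by $\Omega$ and $k((s))$ has transcendence degree at most one over $k((s))$. Hence there is a nontrivial relation
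$$\sum_{i=1}^r c_i\,m_i(q(s))=0,\qquad c_i\in k((s)),\tag{3}$$
where the $m_i$ are distinct monomials in $t$ and $\sigma$.

For $g\in\mathcal A$ we have $g(q(s))=\sum_n g^{(n)}(q)\,(q(s)-q)^n/n!$, and $D$ kills $q$ and every $g^{(n)}(q)$. Thus
$$D\,g(q(s))=g'(q(s))\,Dq(s),\qquad Dq(s)=s+O(s^2)\ne0.$$
Applying $(Dq(s))^{-1}D$ repeatedly to (3) gives $\sum_i c_i\,m_i^{(n)}(q(s))=0$ for all $n$. So the Wronskian of $m_1,\dots,m_r$ vanishes at $q(s)$.

Put $s=0$. Since $q$ is nonconstant, the Wronskian vanishes identically. The analytic functions $m_i$ are then linearly dependent over $\mathbb R$, which contradicts the transcendence of $\sigma$.

*Case 3: $\sigma$ is algebraic and irrational.* The algebraic function $\sigma$ has a branch point $\rho\in\mathbb C\setminus\mathbb R$. Otherwise it would continue meromorphically to both half-planes, hence to $\mathbb C$, and so be rational.

We show by induction on $\ell\le L$ that $X$ has no component in layer $\ell$. Assume this for the layers below $\ell$, and fix their parameters at those of a generic point of $U$. Integral curves stay in this slice.

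Let $F=F_{\ell-1}\otimes_{\mathbb R}\mathbb C$. Choose a normal projective variety $Y$ with function field $F$ on which $(1:h^{\ell-1})$ is a morphism to projective space. By Bertini's theorem, for $(w,b)$ in a nonempty Zariski open set, the function $w\cdot h^{\ell-1}+b-\rho$ has a reduced zero divisor $Z(w,b)$, and its pole divisor does not depend on $(w,b)$.

For real $(w,b)$ in this set with $w\neq0$, the divisor $Z(w,b)$ determines $(w,b)$. Indeed, since $1$ and the coordinates of $h^{\ell-1}$ are independent, it determines $(w,b-\rho)$ up to a scalar. The scalar is real because $w$ is real, and it equals $1$ because $\operatorname{Im}\rho\ne0$.

Fix $v$ in layer $\ell$. Almost every point of the slice is generic and has $(w_v,b_v)$ in this Zariski open set. On the integral curve through such a point, the same holds for all but countably many $s$. Consider only those $s$.

The space $V$ consists of algebraic functions, so it lies in a finite Galois extension $F^*$ of $F$. By (2), $\sigma(q_v(s))\in F^*$. By Lemma 2(a), applied to real and imaginary parts, the minimal polynomial of $\sigma$ remains irreducible over $F$ after substituting $t=q_v(s)$. So $F^*$ contains its splitting field over $\mathbb C(q_v(s))$. That field is ramified at every place above $q_v(s)=\rho$.

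Since $q_v(s)-\rho$ vanishes to order one on each component of $Z(w_v(s),b_v(s))$, each such component ramifies in $F^*$. Only finitely many prime divisors of $Y$ ramify in $F^*$. Hence $(w_v(s),b_v(s))$ takes finitely many values, and by continuity it is constant. So the layer-$\ell$ components of $X$ vanish on a dense subset of $U$, and therefore everywhere. ∎

**Proposition 8.** *For generic $\theta$, $\dot f=0$ implies $\dot\theta=0$.*

*Proof.* We use induction on $L$, the case $L=0$ being clear. Suppose that the maximal rank of $\dot\theta\mapsto\dot f$ is less than $P$. On some open set there is then a nowhere vanishing analytic vector field $X$ with $Xf=0$. Its flow preserves $f$, and hence $T_\theta$.

At a generic point, take $\dot\theta=X$. Proposition 7 gives $\dot q_j=\lambda_jq_j+\mu_j$ in layer $L$. For any output coordinate, with weights $a_j$ and bias $c$, we obtain
$$\dot c+\sum_j\big(\dot a_j\sigma+a_j(\lambda_jt+\mu_j)\sigma'\big)(q_j)=0 .$$
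By Lemma 2(b), each function in parentheses is a polynomial. By Lemma 1(a), $\dot a_j=\lambda_j=\mu_j=0$, and then $\dot c=0$.

Thus the output layer is stationary and $\dot q^L=0$. The induction hypothesis for the network $q^L$ gives $X=0$ at this point, a contradiction. ∎

This proves (A1). Applying Proposition 8 to the scalar network $q_j$, for $j$ in layer $L$, gives the following at generic $\theta$:
$$\dot q_j\in\operatorname{span}(1,q_j)\ \Longrightarrow\ \dot\theta\text{ vanishes in layers }<L,\ \text{ and }\ \dot w_j\in\mathbb Rw_j.\tag{4}$$

## 6. Identifiability

We prove (A2) by induction on $L$. Networks that agree on an open set agree everywhere, by analyticity.

### Reduction to a local statement

There are finitely many architectures $\tilde{\mathbf n}$ with $\tilde P:=P(\tilde{\mathbf n})\le P$. Fix one with the same input and output dimensions as $\mathbf n$. The set
$$\mathcal Z=\{(\theta,\tilde\theta):f_\theta=\tilde f_{\tilde\theta}\}$$
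is the zero set of the analytic function $\int_{[0,1]^d}|f_\theta-\tilde f_{\tilde\theta}|^2\,dx$. Every real-analytic set is a countable union of analytic submanifolds [13]. By Sard's theorem, almost every $\theta$ is generic and is a regular value of the projection to $\mathbb R^P$ of each of these submanifolds.

For such a $\theta$ and **any** $(\theta,\tilde\theta)\in\mathcal Z$, a local section of the projection gives an analytic map $\varphi$ near $\theta$ with $\varphi(\theta)=\tilde\theta$ and $f=\tilde f\circ\varphi$. By Proposition 8, $d\varphi$ is injective at $\theta$. Hence $\tilde P=P$, and $\varphi$ is a local diffeomorphism. It remains to prove the following, assuming (A2) for smaller $L$.

**Claim.** *Let $\varphi:U\to\tilde U$ be an analytic diffeomorphism between nonempty connected open parameter sets, with $f_\theta=\tilde f_{\varphi(\theta)}$. Then $\tilde{\mathbf n}=\mathbf n$, and $\varphi$ is the restriction of an element of $\Gamma$.*

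By Lemma 2(b), a generic network with a hidden layer is not affine. So if $L=0$ or $\tilde L=0$, then both vanish and $\varphi$ is the identity. Assume $L,\tilde L\ge1$.

Since $\Gamma$ is countable and $\varphi$ is analytic, it suffices to prove that $\tilde{\mathbf n}=\mathbf n$ and that $\varphi(\theta)\in\Gamma\theta$ on a set of positive measure. We may therefore shrink $U$. Arrange that the three conditions listed in Section 2 hold throughout $U$ and $\tilde U$.

We regard quantities of the second network as functions on $U$. Below, $q_i,h_i$ and $\tilde q_j$ refer to the last hidden layers, and $a_i,\tilde a_j$ are the weights of the first output. Both $\theta$ and $\varphi(\theta)$ are generic for almost every $\theta$. Identities obtained at such points extend to $U$ by continuity.

### Step 1: each neuron is a sum of functions of the other network's neurons

Let $X_i=\partial/\partial a_i$. The function $f$ and its parameter derivatives are affine in $a_i$, and $\tilde T_{\varphi(\theta)}=T_\theta$. So $\varphi_*X_i$ satisfies the hypotheses of Proposition 7 for the second network. Hence
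$$X_i\tilde q_j=\lambda_{ij}\tilde q_j+\mu_{ij},$$
with coefficients analytic on $U$. Differentiating $f_1=\tilde f_1$ gives
$$h_i=\gamma_i+\sum_j g_{ij}(\tilde q_j),\qquad g_{ij}=(X_i\tilde a_j)\,\sigma+\tilde a_j(\lambda_{ij}t+\mu_{ij})\,\sigma',\tag{5}$$
where $\gamma_i$ depends only on $\theta$.

Apply $X_i$ again. Since $X_ih_i=0$, Lemma 2(b) gives
$$X_ig_{ij}+(\lambda_{ij}t+\mu_{ij})\,g_{ij}'\in\mathbb R[t].$$
The left side equals $\tilde a_j(\lambda_{ij}t+\mu_{ij})^2\sigma''$ modulo $\operatorname{span}(\sigma,\sigma',t\sigma')$. By Lemma 1(b), $\lambda_{ij}$ vanishes identically on $U$.

The same relation now reads $\mu_{ij}^2\sigma''\in\operatorname{span}(\sigma,\sigma')+\mathbb R[t]$. By the definition of $\mathcal S$, it follows that $g_{ij}\in\mathcal S$ throughout $U$.

### Step 2: each sum has only one term

Shrink $U$ so that the sets $J(i)=\{j:g_{ij}\ne0\}$ are constant. They are nonempty, because $h_i$ is nonconstant. Let $\mathcal V$ be the space of parameter variations in layers $L$ and $L+1$, and define $\tilde{\mathcal V}$ likewise.

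If a tangent vector has $\dot h_i=0$, then by (5)
$$\sum_j\big(\dot g_{ij}(\tilde q_j)+g_{ij}'(\tilde q_j)\,\dot{\tilde q}_j\big)$$
is constant. By Proposition 6 and (4), its image under $d\varphi$ vanishes in layers $<\tilde L$ and satisfies $\dot{\tilde w}_j\in\mathbb R\tilde w_j$ for all $j\in J(i)$.

Each coordinate direction in $\mathcal V$ moves at most one $h_i$, and $n_L\ge2$. Therefore $d\varphi(\mathcal V)\subset\tilde{\mathcal V}$. The same argument for $\varphi^{-1}$ gives
$$d\varphi(\mathcal V)=\tilde{\mathcal V}.\tag{6}$$

Suppose $j\in J(i)\cap J(i')$ with $i\ne i'$. Every coordinate direction in $\mathcal V$ fixes $h_i$ or $h_{i'}$. By (6), every vector of $\tilde{\mathcal V}$ then satisfies $\dot{\tilde w}_j\in\mathbb R\tilde w_j$. This is false, because $\tilde w_j$ has at least two entries.

So the $J(i)$ are disjoint, and $n_L\le\tilde n_{\tilde L}$. By symmetry the widths are equal. After relabelling, $J(i)=\{i\}$.

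Substituting (5) into $f_1=\tilde f_1$ shows that $\sum_i(a_ig_{ii}-\tilde a_i\sigma)(\tilde q_i)$ is constant. Lemmas 2(b) and 1(a) give $a_ig_{ii}=\tilde a_i\sigma$. Hence, on $U$,
$$\sigma(q_i)=\alpha_i\,\sigma(\tilde q_i)+\gamma_i,\qquad \alpha_i=\tilde a_i/a_i\ne0.\tag{7}$$

### Step 3: matched neurons differ by a symmetry

Fix $\theta\in U$ and $k\ne i$, and put $q=q_i$, $y=q_k$. Move $\theta$ by adding $s(w_k,b_k)$ to $(w_i,b_i)$, so that $q_i(s)=q+sy$. By (6), the layers $<\tilde L$ of the second network do not move. So $\tilde q_i(s)$ stays in a fixed finite-dimensional space $H$.

Choose an input at which $dq\wedge dy\ne0$ and $\sigma'(\tilde q_i)\ne0$. Near it, invert $\sigma$ in (7) to get
$$\tilde q_i(s)=\psi(s,\,q+sy)$$
with $\psi$ analytic. Write $\psi_0=\psi(0,\cdot)$.

The $r$-th $s$-derivative at $s=0$ belongs to $H$. It is a polynomial in $y$ of degree at most $r$, whose coefficients are functions of $q$, and its $y^r$-coefficient is $\psi_0^{(r)}(q)$. Now $q$ and $y$ are independent local coordinates. If no $\psi_0^{(r)}$ vanished identically, these derivatives would be infinitely many independent elements of $H$. So $\psi_0$ is a polynomial.

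Thus $\tilde q_i$ is a polynomial in $q_i$. By symmetry, $q_i$ is a polynomial in $\tilde q_i$. Both polynomials must have degree one. So $\tilde q_i=\lambda q_i+\mu$ with $\lambda\ne0$, and by analyticity (7) is a symmetry of $\sigma$.

### Step 4: remove the last layer

For each $\theta\in U$, apply the permutation from Step 2 and the symmetries from Step 3 to $\varphi(\theta)$. This makes $\tilde q^{\tilde L}=q^L$.

These two truncated networks have the same number of parameters, since $P=\tilde P$ and the removed output layers have the same size. By the induction hypothesis, for almost every $\theta$ their architectures agree, and their parameters agree after further permutations and symmetries in layers $<L$. In particular $\tilde{\mathbf n}=\mathbf n$.

Finally, $1,h_1,\dots,h_{n_L}$ are generically independent by Lemma 2(b), so the output layers agree as well. Hence $\varphi(\theta)\in\Gamma\theta$ for almost every $\theta\in U$. This proves the Claim and part (A). ∎

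## 7. The exceptional activations

Let $\sigma=\alpha e^{\kappa t}+p$, where $p$ has degree at most $r\ge0$. In the architecture $(2,m,1)$,
$$f_\theta(x)=\alpha\sum_{j=1}^m a_je^{\kappa b_j}e^{\kappa w_j\cdot x}+\Big(c+\sum_{j=1}^m a_j\,p(w_j\cdot x+b_j)\Big).$$
This depends on $\theta$ only through the $3m$ numbers $(a_je^{\kappa b_j},w_j)_j$ and the $M=\binom{r+2}{2}$ coefficients of the polynomial in parentheses.

If $m\ge M$, then $P=4m+1>3m+M$. So $\theta\mapsto f_\theta$ factors through an analytic map to a space of smaller dimension. That map has locally constant rank off a null set. By the constant rank theorem, almost every $\theta$ lies on a nonconstant curve in its fibre. This proves (B). ∎
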